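\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ld}{\underline{d}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Two-phase elliptic measure for measurable coefficients]{The Hausdorff dimension of two-phase elliptic measure for measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the elliptic measures of two disjoint bounded domains in $\R^{n+1}$ are mutually absolutely continuous on a set of positive measure. With no further assumption on the domains, and for any measurable uniformly elliptic matrix $A$, we show that their common part has Hausdorff dimension at least $n-k^2$, where $k=\|(A-Id)(A+Id)^{-1}\|_\infty$. It has dimension at most $n+k^2+o(k^2)$ as $k\to0$, and at most $1+k^2$ in the plane. The order $k^2$ is optimal in both directions. This extends the dimension theorem of Kenig, Preiss and Toro to measurable coefficients, and gives higher-dimensional counterparts of the quasiconformal bounds of Smirnov and of Prause and Smirnov. We also extend Tsirelson's theorem on triple points to small $k$.
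\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper bounds the dimension of the set where the elliptic measures of two disjoint domains are mutually absolutely continuous. The coefficients are only measurable, and the results hold in every ambient dimension.

Let $A$ be a real, measurable, uniformly elliptic matrix on $\R^{n+1}$, $n\ge1$, not necessarily symmetric, and let $L_A=-\divv(A\nabla\cdot)$. For a bounded domain $\Omega$ we denote by $\omega_{\Omega,A}^p$ the elliptic measure with pole $p\in\Omega$. Its null sets do not depend on $p$. We measure ellipticity by
\[
k=k(A)=\operatorname*{ess\,sup}_x\big\|(A(x)-Id)(A(x)+Id)^{-1}\big\|\in[0,1).
\]
If $A$ is symmetric with eigenvalues in $[\lambda^{-1},\lambda]$, then $k\le(\lambda-1)/(\lambda+1)$. The lower local dimension of a measure $\mu$ is
\[
\ld(\mu,x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
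\]
If $s\le\ld(\mu,\cdot)\le t$ almost everywhere on a set $E$, then every subset of $E$ of positive measure has Hausdorff dimension at least $s$, and $\mu|_E$ is carried by a set of dimension at most $t$.

For a single planar domain, Guill\'en-Mola \cite{GM} showed that elliptic measure is equivalent to a quasiconformal image of a harmonic measure. In terms of $k$, his argument gives $\dim_\HH\omega_{\Omega,A}\le1+k$, and $\dim_\HH\omega_{\Omega,A}\ge1-k$ if $\Omega$ is simply connected. This factorization is not available for $n\ge2$. There even harmonic measure can have dimension above or below $n$ on topological balls \cite{Wo}, and the largest possible dimension is unknown. See \cite{BJ} for recent bounds, and \cite[Challenge 10]{ABG} for the question of how the dimension depends on the ellipticity.

The situation is more rigid when the boundary is seen from two sides. If the harmonic measures of two disjoint domains are mutually absolutely continuous on a set, then their common part is $n$-rectifiable. In the plane this is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ} and to Bishop \cite{Bi}. In higher dimensions Kenig, Preiss and Toro \cite{KPT} proved that the common part has dimension $n$ for two-sided NTA domains, and rectifiability was obtained by Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT,AMTV}. Tsirelson \cite{Ts} proved that three disjoint domains have no common part; see also \cite{TV}.

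There are versions of the two-phase theorems for coefficients that are of vanishing mean oscillation \cite{AM}, H\"older continuous \cite{Pu}, or close at small scales to a different constant matrix on each side \cite{GS}. In all of them the blow-ups solve equations with constant coefficients. For measurable coefficients this is no longer so, and elliptic measure can be singular even on a smooth boundary \cite{CFK}. We show that the dimension of the common part is nevertheless controlled, with an error that is quadratic in $k$.

Throughout, the \emph{two-phase assumption} means the following: $\Omega_1,\Omega_2\subset\R^{n+1}$ are disjoint bounded domains, $\omega_i=\omega_{\Omega_i,A}$, and $E\subset\partial\Omega_1\cap\partial\Omega_2$ is a Borel set with
\[
\omega_1|_E\ll\omega_2|_E\ll\omega_1|_E.
\]
No capacity density or Wiener regularity is required, and the values of $A$ in the two domains need not be related.

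\begin{theorem}\label{thm:lower}
Under the two-phase assumption, for every $n\ge1$ and every uniformly elliptic $A$,
\[
\ld(\omega_1,x)\ge n-k^2\qquad\text{for $\omega_1$-a.e. }x\in E.
\]
\end{theorem}

For symmetric $A$ with ellipticity constant $\lambda$, this gives the lower bound $n-1+4\lambda/(\lambda+1)^2$.

\begin{theorem}\label{thm:upper}
For every $n\ge1$ and $\eta>0$ there is $k_1(n,\eta)>0$ such that, under the two-phase assumption with $k\le k_1$,
\[
\ld(\omega_1,x)\le n+(1+\eta)k^2\qquad\text{for $\omega_1$-a.e. }x\in E.
\]
If $n=1$, then $\ld(\omega_1,x)\le1+k^2$ for $\omega_1$-a.e. $x\in E$, for every $k<1$.
\end{theorem}

The quadratic order cannot be improved in either theorem.

\begin{propo}\label{prop:sharp}
There is an absolute constant $c>0$ with the following property. For every $n\ge1$ and every small $k>0$, there is a two-phase configuration with $A$ symmetric, $k(A)\le k$, $\omega_1(E)>0$ and $\ld(\omega_1,\cdot)\le n-ck^2$ a.e. on $E$. There is another with $\ld(\omega_1,\cdot)\ge n+ck^2$ a.e. on $E$.
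\end{propo}

The numbers $1\pm k^2$ are familiar from planar quasiconformal mappings. Smirnov \cite{Sm} proved that a $k$-quasicircle has dimension at most $1+k^2$. Prause and Smirnov \cite{PS} proved that a $k$-quasisymmetric map of the line sends sets of dimension one to sets of dimension at least $1-k^2$; see also \cite{HPS}. The planar case of our theorems is close to these results, and we deduce the planar upper bound directly from \cite{GM,Bi,Sm}. The main content of this paper is the case $n\ge2$, where holomorphic motions cannot be used. In that case our upper bound is asymptotic: we do not decide for which $k$ the bound $n+k^2$ itself holds. Nor do we claim that the coefficient $1$ of $k^2$ is optimal.

The following comparison replaces the quasiconformal factorization. It concerns a single, arbitrary domain.

\begin{theorem}\label{thm:comp}
Let $\Omega\subset\R^{n+1}$ be a bounded domain, $\omega=\omega^p_{\Omega,A}$, and let $g$ be the Green function of $\Omega$ for the Laplacian with pole $p$, extended by zero. For $\omega$-a.e. $x$, every $0<\kappa<1-k^2$ and every $\delta>0$,
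\[
\omega(B(x,r))\le r^{n-1-\delta}\Big(\sup_{B(x,4r)}g\Big)^{\kappa}\qquad\text{for all small }r.
\]
\end{theorem}

The proof rests on a Picone-type identity for the two Green functions. Theorem~\ref{thm:lower} follows by applying the Alt--Caffarelli--Friedman estimate to the harmonic Green functions. Thus no monotonicity formula for $L_A$ is needed.

For the upper bound we first prove that two-phase points are almost flat.

\begin{theorem}\label{thm:flat}
There are $k_0(n)>0$ and $C(n)$ such that, under the two-phase assumption with $k\le k_0$, for $\omega_1$-a.e. $x\in E$,
\[
\limsup_{r\to0}\ \inf_\Pi\frac{|B(x,r)\cap\Pi\setminus\Omega_1|+|B(x,r)\setminus(\Pi\cup\Omega_2)|}{|B(x,r)|}\le Ck,
\]
where the infimum is over half-spaces $\Pi$ with $x\in\partial\Pi$.
\end{theorem}

We then bound the excess of dimension by the deficit in the Gaussian gradient inequality of Bakry and Ledoux \cite{BL}, and estimate this deficit to second order in $k$. Our methods also limit the number of phases.

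\begin{coro}\label{coro:phases}
Suppose that the elliptic measures of $m$ pairwise disjoint bounded domains in $\R^{n+1}$ are mutually absolutely continuous on a set of positive measure. Then
\[
m\le4\exp\Big(\frac4{1-k^2}-3\Big).
\]
If $k$ is small enough, depending only on $n$, then $m\le2$.
\end{coro}

For $k=0$ the first bound is Bishop's bound $m\le10$ from \cite{Bi}, and the second is Tsirelson's theorem.

\section{Preliminaries}

\subsection{Notation}
We put $N=n+1$ and write $z=(z',z_N)\in\R^n\times\R$. Balls are open, $B_r=B(0,r)$, and $\fint$ denotes an average. We write $a\lesssim b$ if $a\le Cb$. In Section~\ref{sec:comp} the constant may depend on all the fixed data. In Sections~\ref{sec:blow} and~\ref{sec:upper} it depends only on $n$, unless stated otherwise. For a function $U$ we set $H_U(r)=(\fint_{B_r}U^2)^{1/2}$. We use the differentiation theorems for Radon measures \cite[Chapter 2]{Ma} without further comment.

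\subsection{The constant $k$}
Write $M=A^T$. Then $k(M)=k(A)$, so $|M\xi-\xi|\le k|M\xi+\xi|$ for all $\xi$. For vectors $J,\xi$ we have $|J+\xi|^2-|J-\xi|^2=4J\cdot\xi$. Hence $|J-\xi|\le k|J+\xi|$ is equivalent to each of
\begin{equation}\label{eq:k}
|J+\xi|^2\le\frac4{1-k^2}\,J\cdot\xi,\qquad |J-\xi|^2\le\frac{4k^2}{1-k^2}\,J\cdot\xi,
\end{equation}
and it implies
\begin{equation}\label{eq:eps}
|J-\xi|\le\ve|\xi|,\qquad\text{where }\ve=\frac{2k}{1-k}.
\end{equation}

\subsection{The Green function and elliptic measure}
Let $\Omega$ be a bounded domain and $\omega=\omega^p_{\Omega,A}$. Let $u$ be the Green function of $L_{A^T}$ with pole $p$, extended by zero. It is positive and continuous in $\Omega\setminus\{p\}$, and it lies in $W_0^{1,s}(\Omega)$ for $s<N/n$. If $\zeta$ is smooth and vanishes near $p$, then $\zeta u\in W_0^{1,2}(\Omega)\cap L^\infty$. Moreover,
\begin{equation}\label{eq:green}
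\int M\nabla u\cdot\nabla\psi=\psi(p)-\int\psi\,d\omega,\qquad\psi\in C_c^\infty(\R^N).
\end{equation}
For Wiener regular domains these standard facts can be found in \cite[Section 5]{GM} and the references there. They pass to arbitrary bounded domains by exhaustion. In particular, the left side of \eqref{eq:green} vanishes for all $\psi\in W_0^{1,2}(\Omega)$ that vanish near $p$.

By \eqref{eq:green}, $u$ is a nonnegative subsolution in $\R^N\setminus\{p\}$. The estimates of Moser and Caccioppoli, together with \eqref{eq:green}, give
\begin{equation}\label{eq:basic}
\sup_{B(x,sr)}u+r\Big(\fint_{B(x,sr)}|\nabla u|^2\Big)^{1/2}+r^{1-n}\omega(B(x,sr))\le C_{s}\Big(\fint_{B(x,r)}u^2\Big)^{1/2}
\end{equation}
for $0<s<1$ and $p\notin\overline{B(x,r)}$. The constant depends only on $s$, $n$ and an upper bound for $k$.

\section{Comparison with the harmonic Green function and proof of Theorems~\ref{thm:comp} and~\ref{thm:lower}}\label{sec:comp}

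\subsection{A Picone-type estimate}
Let $\Omega,\omega,g$ be as in Theorem~\ref{thm:comp}, and let $u$ be as above. Fix a ball $B_*$ centered at $p$ whose closure lies in $\Omega$.

\begin{lemma}\label{lem:picone}
For every $\gamma>1/(1-k^2)$ there is $\theta\in(0,1/\gamma)$ such that
\[
\int_{\Omega\setminus B_*}\frac{|\nabla u|^2}{u}\Big(\frac{u^\gamma}{g}\Big)^\theta<\infty.
\]
\end{lemma}

\begin{proof}
For $b\in\{\gamma\theta,1\}$ consider the quadratic form
\[
\mathcal Q_b(X,Y)=\frac b\theta\,MX\cdot X-\big(MX+(1+b)X\big)\cdot Y+(1+\theta)|Y|^2 .
\]
Minimizing in $Y$ gives
\[
\mathcal Q_b(X,Y)\ge\frac b\theta\,MX\cdot X-\frac14|MX+(1+b)X|^2.
\]
If $b=\gamma\theta$, then by \eqref{eq:k} the right side is at least $\big(\gamma-\frac1{1-k^2}\big)MX\cdot X-C\theta|X|^2$. If $b=1$, it is at least $\theta^{-1}MX\cdot X-C|X|^2$. So we can fix $\theta<1/\gamma$ such that $\mathcal Q_b(X,Y)\ge c|X|^2$ in both cases, with $c>0$.

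Let $0<\delta<1$, $v=g+\delta$ and $\beta(s)=\min(s^{\gamma\theta},\delta^{\gamma\theta-1}s)$. Let $\zeta\ge0$ be smooth, equal to $0$ near $p$ and to $1$ outside $B_*$. Since $\beta$ is Lipschitz and $\beta(0)=0$, the functions $\zeta\beta(u)v^{-\theta}$ and $\zeta u\beta(u)v^{-1-\theta}$ belong to $W_0^{1,2}(\Omega)$. Therefore
\[
\frac1\theta\int_\Omega M\nabla u\cdot\nabla\big(\zeta\beta(u)v^{-\theta}\big)-\int_\Omega\nabla v\cdot\nabla\big(\zeta u\beta(u)v^{-1-\theta}\big)=0.
\]
The terms without $\nabla\zeta$ add up to
\[
\int_\Omega\zeta\,u\beta(u)v^{-\theta}\,\mathcal Q_b\Big(\frac{\nabla u}u,\frac{\nabla v}v\Big),
\]
where $b=1$ on $\{u\le\delta\}$ and $b=\gamma\theta$ on $\{u>\delta\}$. The terms with $\nabla\zeta$ are supported in a compact subset of $\Omega\setminus\{p\}$, so they are bounded independently of $\delta$. Hence
\[
\int_{\Omega\setminus B_*}u^{-1}\beta(u)v^{-\theta}|\nabla u|^2\le C.
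\]
Let $\delta\to0$ and apply Fatou's lemma.
\end{proof}

The next lemma allows us to localize this estimate with no capacity density condition.

\begin{lemma}\label{lem:level}
There is $c>0$ such that, if $B=B(x,r)$, $2B\cap B_*=\emptyset$ and $s=c\,r^{1-n}\omega(B)$, then
\[
\int_{2B\cap\{u<s\}}|\nabla u|^2\ge c\,s\,\omega(B).
\]
\end{lemma}

\begin{proof}
Take $\psi\in C_c^\infty(2B)$ with $\one_B\le\psi\le1$ and $|\nabla\psi|\lesssim1/r$. Write $s\psi=\psi(s-u)^++\psi\min(u,s)$. The last function lies in $W_0^{1,2}(\Omega)$. By \eqref{eq:green} and Young's inequality,
\[
s\,\omega(B)\le-\int M\nabla u\cdot\nabla\big(\psi(s-u)^+\big)\le C\int_{2B\cap\{u<s\}}|\nabla u|^2+Cs^2r^{n-1}.
\]
If $c$ is small, the last term is at most half of the left side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
It suffices to treat countably many pairs $(\kappa,\delta)$, so fix one. Let $\gamma=1/\kappa$, and let $\Sigma$ be the finite measure on $\Omega\setminus B_*$ whose density is the integrand in Lemma~\ref{lem:picone}. For $x\in\operatorname{supp}\omega$ put
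\[
T(x,r)=\frac{\big(r^{1-n}\omega(B(x,r))\big)^\gamma}{\sup_{B(x,2r)}g}.
\]
Since $\gamma\theta<1$, we have $u^{\gamma\theta-1}\ge s^{\gamma\theta-1}$ on $\{0<u<s\}$. So for small $r$, Lemma~\ref{lem:level} gives
\[
\Sigma(B(x,2r))\gtrsim T(x,r)^\theta\,\omega(B(x,r)).
\]
By Fubini's theorem,
\[
\int T(x,r)^\theta\,d\omega(x)\lesssim\int\int_{B(y,2r)}\frac{d\omega(x)}{\omega(B(x,r))}\,d\Sigma(y)\lesssim\Sigma(\R^N).
\]
In the last step we covered $B(y,2r)$ by $C(n)$ balls of radius $r/2$, each of which contributes at most $1$ to the inner integral.

By the Borel--Cantelli lemma, for $\omega$-a.e. $x$ we have $T(x,2^{-j})\le2^{j\delta/2}$ for all large $j$. Given a small $r$, apply this with $r\le2^{-j}<2r$.
\end{proof}

\subsection{Several phases. Proof of Theorem~\ref{thm:lower}}
Define
\[
\alpha(S)=\begin{cases}2(1-S),&1/4\le S\le1,\\[2pt] \frac32+\frac12\log\frac1{4S},&0<S\le1/4.\end{cases}
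\]
This function is convex and decreasing, and $\alpha(1/2)=1$. The following estimate is classical.

\begin{lemma}\label{lem:acf}
Let $g_1,\dots,g_m$, $m\ge2$, be harmonic Green functions of pairwise disjoint bounded domains with a common boundary point $x$. Then, for small $r$,
\[
\prod_{i=1}^m\sup_{B(x,r)}g_i\lesssim r^{m\alpha(1/m)}.
\]
\end{lemma}

\begin{proof}
Take $x=0$. Adding a dummy variable if $N=2$, we may assume $N\ge3$. Fix $R$ such that $\overline{B_{2R}}$ contains no pole. It suffices to prove the estimate, with a uniform constant, for the Green functions $v_i\le g_i$ of smooth relatively compact subdomains.

Put $I_i(r)=\int_{B_r}|\nabla v_i|^2|y|^{2-N}dy$. We have $v_i(0)=0$ and $\Delta(v_i^2)=2|\nabla v_i|^2$. Green's formula and subharmonicity therefore give
\[
\sup_{B_{r/2}}v_i^2\lesssim I_i(r)\lesssim\sup_{B_{2r}}v_i^2 .
\]
Let $S_i(r)$ be the proportion of $\partial B_r$ on which $v_i>0$. The Alt--Caffarelli--Friedman computation, combined with the Friedland--Hayman inequality, gives
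\[
rI_i'(r)\ge2\alpha(S_i(r))I_i(r)
\]
for a.e. $r<R$ with $I_i(r)>0$; see \cite[proof of Lemma 5.1]{ACF} and \cite{FH}. Since $\sum_iS_i\le1$, we have $\sum_i\alpha(S_i)\ge m\alpha(1/m)$. Integrating from $r$ to $R$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} and of the first part of Corollary~\ref{coro:phases}]
Let the elliptic measures $\omega_1,\dots,\omega_m$ of pairwise disjoint domains be mutually absolutely continuous on $E$. For $\omega_1$-a.e. $x\in E$, each quotient $\omega_i(B(x,r))/\omega_1(B(x,r))$ has a positive finite limit as $r\to0$, and Theorem~\ref{thm:comp} applies to every $\omega_i$ at $x$. Multiply the $m$ estimates and use Lemma~\ref{lem:acf}. This gives
\[
\omega_1(B(x,r))\le C_x\,r^{n-1-\delta+\kappa\alpha(1/m)}
\]
for small $r$. Letting $\delta\to0$ and $\kappa\to1-k^2$, we obtain
\[
\ld(\omega_1,x)\ge n-1+(1-k^2)\,\alpha(1/m).
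\]
For $m=2$ this is Theorem~\ref{thm:lower}. Since $\ld(\omega_1,\cdot)\le n+1$ almost everywhere, $\omega_1(E)>0$ forces $\alpha(1/m)\le2/(1-k^2)$. This is the stated bound on $m$.
\end{proof}

\section{Blow-ups at two-phase points and proof of Theorem~\ref{thm:flat}}\label{sec:blow}

In this section and the next, $k\in(0,1/2]$ denotes any upper bound for $k(A)$, and $\ve$ is given by \eqref{eq:eps}. The case $k(A)=0$ follows by letting $k\to0$. As in \cite{KPT,AMT}, we blow up a weighted difference of the two Green functions.

\subsection{Rescaling and compactness}
Let $u_1,u_2$ be the Green functions of $L_{A^T}$ in $\Omega_1,\Omega_2$. Call $x\in E$ \emph{good} if there is $h(x)\in(0,\infty)$ such that, as $r\to0$,
\begin{equation}\label{eq:good}
|h(x)\omega_1-\omega_2|(B(x,r))=o\big(\omega_1(B(x,r))\big),\qquad\liminf_{r\to0}r^{-N}\omega_1(B(x,r))>0.
\end{equation}
Then $\omega_1$-a.e. point of $E$ is good, with $h=d\omega_2/d\omega_1$. For a good point $x$ put
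\[
u_x=h(x)u_1-u_2,\qquad H_x(r)=\Big(\fint_{B(x,r)}u_x^2\Big)^{1/2},\qquad u_{x,r}(z)=\frac{u_x(x+rz)}{H_x(r)},
\]
and
\[
\mu_{x,r}^+(S)=\frac{h(x)\,\omega_1(x+rS)}{r^{n-1}H_x(r)},\qquad\mu_{x,r}^-(S)=\frac{\omega_2(x+rS)}{r^{n-1}H_x(r)}.
\]
Away from the rescaled poles, $\divv\big(M(x+r\,\cdot)\nabla u_{x,r}^\pm\big)=\mu_{x,r}^\pm$.

Consider a sequence $(u_j,\mu_j^\pm)$ of such rescalings, in which the domains and the matrix may vary. We call it \emph{admissible} if the rescaled poles tend to infinity and
\[
|\mu_j^+-\mu_j^-|(B_R)=o(\mu_j^+(B_R))\qquad\text{for every }R>0.
\]
By \eqref{eq:good}, this holds whenever the radii are chosen small enough.

\begin{lemma}\label{lem:compact}
Consider an admissible sequence with $k(A_j)\le k_j\to k\in[0,1/2]$, such that $u_j$ is bounded in $L^2(B_R)$. Along a subsequence, $u_j\to U$ in $L^2_\loc(B_R)$ and weakly in $W^{1,2}_\loc(B_R)$, and $\mu_j^+\rightharpoonup\nu$ in $B_R$. Moreover,
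\begin{equation}\label{eq:limit}
\Delta U=-\divv F,\qquad|F|\le\ve|\nabla U|,\qquad\nu=\Delta U^++\divv G,
\end{equation}
where $\|G\|_{L^2(B_s)}\le\ve\limsup_j\|\nabla u_j\|_{L^2(B_s)}$ for $s<R$.
\end{lemma}

\begin{proof}
The convergence follows from \eqref{eq:basic}. Let $M_j$ be the rescaled matrices. We may assume that $J_j=M_j\nabla u_j\rightharpoonup J$ and $(M_j-Id)\nabla u_j^+\rightharpoonup G$ in $L^2_\loc$. The statements about $\nu$ and $G$ follow, and $\divv J=0$ by admissibility.

For $\psi\in C_c^\infty(B_R)$, test the equation of $u_j^\pm$ with $\psi u_j^\pm$. This gives
\[
\int\psi\,J_j\cdot\nabla u_j=-\int u_jJ_j\cdot\nabla\psi\longrightarrow-\int UJ\cdot\nabla\psi=\int\psi\,J\cdot\nabla U.
\]
By weak lower semicontinuity, the second inequality in \eqref{eq:k} passes from $(J_j,\nabla u_j)$ to $(J,\nabla U)$. Take $F=J-\nabla U$ and use \eqref{eq:eps}.
\end{proof}

Fix $q=4N$. A function satisfying the first two conditions in \eqref{eq:limit} solves a divergence form equation whose matrix is within $\ve$ of the identity. So if $k$ is small, Meyers' estimate \cite{Me} gives
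\begin{equation}\label{eq:meyers}
\Big(\fint_{B_R}|\nabla U|^q\Big)^{1/q}\lesssim R^{-1}H_U(2R)
\end{equation}
whenever these conditions hold in $B_{2R}$. By Morrey's inequality, $U$ is then H\"older continuous with exponent $3/4$.

\subsection{The order of vanishing}
The next lemma is a discrete substitute for frequency monotonicity, of a kind that is used in homogenization \cite{LS}.

\begin{lemma}\label{lem:order}
If $k$ is small, then for every good point $x$ there is $d(x)\in\{0,1,2\}$ such that, for all small $r$ and all $s\le r$,
\begin{equation}\label{eq:pinch}
H_x(r)\lesssim(r/s)^{d(x)+1/2}H_x(s),\qquad\text{and}\qquad H_x(s)\lesssim(s/r)^{d(x)-1/2}H_x(r)\ \text{ if }d(x)\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $b\in\{1/2,3/2,5/2\}$. We claim that, if $k$ is small, then at every good point and for all small $r$,
\[
H_x(r)\le2^bH_x(r/2)\quad\Longrightarrow\quad H_x(r/2)\le2^bH_x(r/4).
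\]
Otherwise there is an admissible sequence of counterexamples with $k_j\to0$. Lemma~\ref{lem:compact} yields a harmonic function $U$ in $B_1$ with
\[
H_U(1)\le1\le2^bH_U(1/2),\qquad2^bH_U(1/4)\le H_U(1/2).
\]
Expanding in homogeneous harmonic polynomials gives $4^{bt}H_U(2^{-t})^2=\sum_{l\ge0}c_l4^{(b-l)t}$, where the $c_l\ge0$ are not all zero. This is strictly convex in $t$, because $b$ is not an integer. But its values at $t=0$ and $t=2$ do not exceed its value at $t=1$. This contradiction proves the claim.

So along $r=2^{-i}$, each of the three inequalities $H_x(r)\le2^bH_x(r/2)$ is either eventually true or eventually false. By \eqref{eq:basic} and \eqref{eq:good} we have $H_x(r)\ge c_xr^2$, so the inequality with $b=5/2$ is eventually true. Let $d(x)+1/2$ be the least $b$ for which it is eventually true. Iteration gives \eqref{eq:pinch} for dyadic radii. The general case follows because $r^NH_x(r)^2$ is nondecreasing.
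\end{proof}

By \eqref{eq:pinch} and Lemma~\ref{lem:compact}, every sequence $r_j\to0$ has a subsequence along which, in all of $\R^N$,
\[
u_{x,r_j}\to U,\qquad\mu^+_{x,r_j}\rightharpoonup\nu,\qquad\one_{\Omega_1}(x+r_j\,\cdot)\overset{*}{\rightharpoonup}\chi\ \text{ in }L^\infty.
\]
We call $(U,\nu,\chi)$ a \emph{blow-up} at $x$. It satisfies \eqref{eq:limit}, $H_U(1)=1$ and
\begin{equation}\label{eq:chi}
\one_{\{U>0\}}\le\chi\le\one_{\{U\ge0\}}.
\end{equation}

\begin{lemma}\label{lem:one}
If $k$ is small, then $d(x)=1$ for $\omega_1$-a.e. $x\in E$.
\end{lemma}

\begin{proof}
\emph{The case $d(x)=0$.} Every blow-up satisfies $H_U(R)\lesssim R^{1/2}$ for $R\ge1$. By \eqref{eq:meyers} and Morrey's inequality,
\[
\operatorname{osc}_{B_s}U\lesssim(s/R)^{3/4}R^{1/2}\longrightarrow0\qquad\text{as }R\to\infty.
\]
So $U\equiv1$ or $U\equiv-1$, and hence $\min_i|\Omega_i\cap B(x,r)|=o(r^N)$. By \eqref{eq:basic},
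\[
\sup_{B(x,r/2)}u_i\lesssim\Big(\frac{|\Omega_i\cap B(x,r)|}{r^N}\Big)^{1/2}\sup_{B(x,r)}u_i.
\]
Thus $\sup_{B(x,r)}u_1\cdot\sup_{B(x,r)}u_2$ decays faster than every power of $r$. On the other hand, each factor is at least $c_xr^2$ by \eqref{eq:basic} and \eqref{eq:good}. So this case does not occur.

\emph{The case $d(x)=2$.} Suppose it occurs on a set of positive measure. Choose a subset $E'$ of positive measure on which $h$ varies by at most a factor $2$, and on which \eqref{eq:pinch} holds below a common radius. Let $x\in E'$ be an $\omega_1$-density point of $E'$. For small $r$, $y\in E'\cap B(x,r)$ and $s\le r$, \eqref{eq:basic} and \eqref{eq:pinch} give
\[
h(x)\,\omega_1(B(y,s/2))\lesssim s^{n-1}(s/r)^{3/2}H_y(r)\lesssim(s/r)^{n+1/2}\,r^{n-1}H_x(r).
\]
Here we used $H_y(r)\lesssim H_x(2r)\lesssim H_x(r)$. Therefore every ball in $B_1$ of radius $\rho\le1/4$ has $\mu^+_{x,r}$-measure at most $C(n)\rho^{n+1/2}+o(1)$ as $r\to0$. The term $o(1)$ accounts for the balls that miss the rescaled set $E'$.

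Suppose this happened for a sequence $k_j\to0$. Choosing the radii small enough and applying Lemma~\ref{lem:compact}, we would obtain a harmonic function $U$ in $B_2$ with $H_U(1)=1$ and $U(0)=0$. The measure $\Delta U^+$ would give mass at most $C\rho^{n+1/2}$ to all balls in $B_1$ of radius $\rho\le1/4$. But it is carried by $\{U=0\}$, which has dimension $n$. So $\Delta U^+=0$ in $B_1$. The maximum principle then gives $U^+\equiv0$ in $B_1$, and hence $U\equiv0$, a contradiction.
\end{proof}

\subsection{Approximation by linear functions}

\begin{lemma}\label{lem:affine}
Let $\Delta W=-\divv f$ in $\R^N$, with $H_W(R)=o(R^2)$ as $R\to\infty$. Put $a_j=(\fint_{B_{2^j}}|f|^q)^{1/q}$, and assume that $S=\sum_{j\ge0}2^{-j}a_j<\infty$. Then there is an affine function $L$ with $L(0)=W(0)$ such that
\[
\Big(\fint_{B_R}|\nabla(W-L)|^q\Big)^{1/q}\lesssim\sum_{j\ge0}\min(1,2^{-j}R)\,a_j\qquad\text{for }R\ge1.
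\]
In particular, $|W(z)-L(z)|\lesssim S\,(1+|z|)^2$.
\end{lemma}

\begin{proof}
Let $f_0=f\one_{B_1}$, and $f_j=f\one_{B_{2^j}\setminus B_{2^{j-1}}}$ for $j\ge1$. Let $V_j$ be the Newtonian potential solving $\Delta V_j=-\divv f_j$. By the Calder\'on--Zygmund inequality, $\|\nabla V_j\|_q\lesssim2^{jN/q}a_j$. For $j\ge1$ the function $V_j$ is harmonic in $B_{2^{j-1}}$. Hence $|\nabla V_j(0)|\lesssim a_j$, and $|\nabla^2V_j|\lesssim2^{-j}a_j$ in $B_{2^{j-2}}$.

Subtract from $V_0$ its value at $0$, and from each other $V_j$ its first order Taylor polynomial at $0$. The $L^q$ average of $|\nabla V_j|$ over $B_R$ is then $\lesssim\min(1,2^{-j}R)a_j$. By Morrey's inequality, $V=\sum_jV_j$ converges locally uniformly, $|V(z)|\lesssim S(1+|z|)^2$, and $V(z)=o(|z|^2)$. By Liouville's theorem, $L=W-V$ is affine.
\end{proof}

\begin{lemma}\label{lem:structure}
Let $k$ be small and let $(U,\nu,\chi)$ be a blow-up at a point with $d(x)=1$. After a rotation, $U=c\,(z_N+\ve W)$, where $c\approx1$, $W(0)=0$ and
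\[
\Delta W=-\divv f,\qquad|f|\le1+\ve|\nabla W|.
\]
For $R\ge1$ and $z,\xi\in B_R$,
\begin{equation}\label{eq:W}
\Big(\fint_{B_R}|\nabla W|^q\Big)^{1/q}\lesssim R^{1/2},\qquad|W(z)-W(\xi)|\lesssim R^{3/4}|z-\xi|^{3/4}.
\end{equation}
Also $\nu=\Delta U^++\divv G$ with $\|G\|_{L^2(B_3)}\lesssim\ve$.
\end{lemma}

\begin{proof}
By \eqref{eq:pinch}, $U(0)=0$ and $H_U(R)\lesssim R^{3/2}$ for $R\ge1$. By \eqref{eq:limit} and \eqref{eq:meyers}, Lemma~\ref{lem:affine} applies to $U$ with $a_j\lesssim\ve2^{j/2}$. It gives a linear function $L$ such that the $L^q$ average of $|\nabla(U-L)|$ over $B_R$ is $\lesssim\ve R^{1/2}$. Thus $H_L(1)=1+O(\ve)$, and after a rotation $L=cz_N$ with $c\approx1$.

Put $W=(U-L)/(c\ve)$ and $f=F/(c\ve)$. The second estimate in \eqref{eq:W} is Morrey's inequality. The bound for $G$ follows from Lemma~\ref{lem:compact}, \eqref{eq:basic} and \eqref{eq:pinch}.
\end{proof}

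\begin{proof}[Proof of Theorem~\ref{thm:flat} and of the second part of Corollary~\ref{coro:phases}]
Let $d(x)=1$, and take a blow-up along radii that realize the upper limit in the theorem. By Lemma~\ref{lem:structure}, $U$ has the sign of $z_N$ in $B_1\cap\{|z_N|>C\ve\}$. Since $\Omega_1=\{u_x>0\}$, $\Omega_2=\{u_x<0\}$ and $u_{x,r_j}\to U$ in $L^2(B_1)$, the theorem follows.

If three disjoint domains had a common part, apply the theorem to each pair. At almost every point of the common part, each domain would have lower Lebesgue density at least $1/2-Ck$. This is impossible when $Ck<1/6$.
\end{proof}

\section{The Gaussian deficit and proof of the first part of Theorem~\ref{thm:upper}}\label{sec:upper}

\subsection{From the deficit to the dimension}
Let $P_t$ denote convolution with the Gaussian density of covariance $t\,Id$, in $\R^N$ or in $\R^n$. Let $\Phi$ be the standard normal distribution function, and $\varphi=\Phi'$. Let $\chi:\R^N\to[0,1]$ be measurable, and equal neither to $0$ a.e. nor to $1$ a.e. Define
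\[
a(z,t)=\Phi^{-1}(P_t\chi(z)),\qquad\delta_\chi(z,t)=1-t|\nabla a(z,t)|^2.
\]
If $\chi$ is the characteristic function of a half-space, then $\delta_\chi=0$. The inequality $\delta_\chi\ge0$ is due to Bakry and Ledoux \cite{BL}, and quantities of this kind appear in stability estimates for Gaussian isoperimetry \cite{El}.

\begin{lemma}\label{lem:deficit}
We have $0\le\delta_\chi\le1$, and for every half-space $\Pi$,
\[
\delta_\chi(z,t)\le\frac{2}{\sqrt t\,\varphi(a(z,t))}\,P_t\big[\,|\chi-\one_\Pi|\dist(\cdot,\partial\Pi)\big](z).
\]
\end{lemma}

\begin{proof}
By translation and scaling, take $z=0$ and $t=1$. Write $\Pi=\{\xi\cdot e+b>0\}$ with $|e|=1$. Let $Z$ be a standard Gaussian vector, and let $\mathcal E$ be the Gaussian average on the right side. Since $\mathbb E[\chi(Z)Z]=\varphi(a)\nabla a$,
\[
\varphi(a)\,e\cdot\nabla a+b\,\Phi(a)=\mathbb E\big[\chi(Z)(Z\cdot e+b)\big]=\mathbb E(Z\cdot e+b)^+-\mathcal E.
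\]
Moreover,
\[
\mathbb E(Z\cdot e+b)^+\ge\mathbb E\big[(Z\cdot e+b)\one_{\{Z\cdot e>-a\}}\big]=\varphi(a)+b\,\Phi(a),
\]
with equality if $b=a$. Thus $\varphi(a)(1-e\cdot\nabla a)\le\mathcal E$, with equality if $b=a$. The equality case, for all $e$, gives $|\nabla a|\le1$. Finally, $1-|\nabla a|^2\le2(1-e\cdot\nabla a)$.
\end{proof}

For $0<\tau<1$ we average the deficit over a range of scales:
\[
D^\tau_\chi(y,r)=\frac1{\log\tau^{-2}}\int_{\tau^2r^2}^{r^2}P_t[\delta_\chi(\cdot,t)](y)\,\frac{dt}t\in[0,1].
\]

\begin{lemma}\label{lem:entropy}
Let $\mu$ be a compactly supported probability measure with $\mu(B(z,r))\le Cr^s$ for all balls. Suppose that there is $t_0>0$ such that $|a(y,t)|\le C$ for $\mu$-a.e. $y$ and all $t\le t_0$. Then, for every $\tau$,
\[
s\le n+\limsup_{r\to0}\int D^\tau_\chi(y,r)\,d\mu(y).
\]
\end{lemma}

\begin{proof}
Let $\rho=P_t\mu$, $\Psi=\varphi(a)$ and $\ell=\log(\rho/\Psi)$. The function $I=\varphi\circ\Phi^{-1}$ satisfies $II''=-1$. Therefore $(\partial_t-\frac12\Delta)\Psi=\frac12|\nabla a|^2\Psi$. Since $(\partial_t-\frac12\Delta)\rho=0$, a direct computation gives
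\[
\Big(\partial_t-\frac12\Delta\Big)(\rho\ell)=-\frac12\rho|\nabla\ell|^2-\frac12\rho|\nabla a|^2\le-\frac{1-\delta_\chi}{2t}\,\rho.
\]
By Lemma~\ref{lem:deficit}, $a(\cdot,t)$ is $t^{-1/2}$-Lipschitz. So $\rho\ell$ has Gaussian decay in $z$, locally uniformly in $t$, and we may integrate over $\R^N\times(t,1)$. Writing $R(t)=\int\rho\ell\,dz$, we get
\[
R(t)\ge R(1)+\frac12\int_t^1\Big(1-\int P_\sigma[\delta_\chi(\cdot,\sigma)]\,d\mu\Big)\frac{d\sigma}\sigma.
\]

For an upper bound, the growth condition on $\mu$ gives $\rho\le C't^{(s-N)/2}$. The Lipschitz bound and the hypothesis on $a$ give $\int\rho\,a^2\,dz\le C'$ for $t\le t_0$. Hence
\[
R(t)\le\frac{N-s}2\log\frac1t+C''.
\]
Compare the two bounds at $t=\tau^{2j}$, divide by $\log(1/t)$, and let $j\to\infty$.
\end{proof}

\subsection{The deficit of a blow-up}
Let $W$ be continuous on $\R^N$, of polynomial growth, and let $w=W(\cdot,0)$. For $y\in\R^n$ put
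\[
\beta_W(y,t)=\min_{L\text{ affine}}P_t[(w-L)^2](y)=P_t(w^2)(y)-(P_tw(y))^2-t|\nabla P_tw(y)|^2
\]
and
\[
Q^\tau_W(y)=\frac1{\log\tau^{-2}}\int_{\tau^2}^1P_t[\beta_W(\cdot,t)](y)\,\frac{dt}{t^2}.
\]
The minimizer $L$ is the first order Taylor polynomial of $P_tw$ at $y$. The function $Q_W^\tau$ is continuous, and $Q_W^\tau(y)^{1/2}$ is a seminorm in $W$.

\begin{lemma}\label{lem:expansion}
Fix $\tau$. As $k\to0$, uniformly over the blow-ups in Lemma~\ref{lem:structure} and over $y\in\overline{B_2}$,
\[
D^\tau_\chi(y,1)\le\ve^2\big(Q^\tau_W(y')+o(1)\big).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\tau$. Let $l=\log(1/\ve)$ and $\tau^2\le t\le1$. The points $|z|>l$ contribute $O(e^{-l^2/8})=o(\ve^2)$ to $P_t[\delta_\chi(\cdot,t)](y)$. So it suffices to prove that
\begin{equation}\label{eq:pointwise}
\delta_\chi(z,t)\le\ve^2\big(t^{-1}\beta_W(z',t)+o(1)\big)\qquad\text{uniformly for }|z|\le l.
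\end{equation}

Let $L$ be the minimizer for $\beta_W(z',t)$. Put $\sigma(\xi)=\xi_N+\ve L(\xi')$ and $\Pi=\{\sigma>0\}$, so that $\dist(\cdot,\partial\Pi)\le|\sigma|$. By \eqref{eq:W}, both $W$ and $L$ are $O(l^C)$ in the ball $|\xi|\le l^2$. The complement of this ball contributes $O(e^{-l^4/8})$ to the Gaussian averages below. This is negligible compared with $\ve^3\varphi(z_N/\sqrt t)$.

Inside the ball, \eqref{eq:chi} shows that $\chi=\one_\Pi=\one_{\{\xi_N>0\}}$ outside the slab $|\xi_N|\le\ve^{0.9}$. Hence $a(z,t)=z_N/\sqrt t+O(\ve^{0.9})$, and in the slab
\begin{equation}\label{eq:density}
\varphi\big((\xi_N-z_N)/\sqrt t\big)=\big(1+O(\ve^{0.8})\big)\,\varphi(a(z,t)).
\end{equation}
Within the ball and the slab, \eqref{eq:W} also gives $|W(\xi)-w(\xi')|\le\ve^{1/2}$ for small $\ve$.

Where $\chi\ne\one_\Pi$, we have $\sigma\cdot(\sigma+\ve(W-L))\le0$. So for fixed $\xi'$, the corresponding values of $\sigma$ lie in the convex hull of $0$ and the two numbers $\ve(L(\xi')-w(\xi')\pm\ve^{1/2})$. Therefore, integrating within the ball,
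\[
\int|\chi-\one_\Pi|\,|\sigma|\,d\xi_N\le\frac{\ve^2}2\Big((w-L)^2(\xi')+O(\ve^{0.4})\Big).
\]
Integrate in $\xi'$ and use \eqref{eq:density}. Since $\beta_W(z',t)=O(l^C)$, we obtain
\[
P_t\big[\,|\chi-\one_\Pi|\dist(\cdot,\partial\Pi)\big](z)\le\frac{\varphi(a(z,t))}{\sqrt t}\,\frac{\ve^2}2\big(\beta_W(z',t)+o(1)\big).
\]
Lemma~\ref{lem:deficit} now gives \eqref{eq:pointwise}.
\end{proof}

The coefficient of $k^2$ comes from the next estimate. Its planar counterpart is the bound for the asymptotic variance of the Beurling transform in \cite{AIPP}.

\begin{lemma}\label{lem:linear}
Let $\Delta W=-\divv f$ in $\R^N$, with $|f|\le1$ and $H_W(R)=o(R^2)$. Then $Q_W^\tau\le C(n)$. Moreover, for every $\eta\in(0,1)$ there is $\tau=\tau(n,\eta)$ such that
\[
\fint_{B'}Q_W^\tau\le\frac14+\eta
\]
for every ball $B'\subset\R^n$ with radius in $[\eta,1]$.
\end{lemma}

\begin{proof}
For $y\in\R^n$ let
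\[
S_f(y,t)=\sum_{j\ge0}2^{-j}\Big(\fint_{B((y,0),2^j\sqrt t)}|f|^q\Big)^{1/q}\le2.
\]
Lemma~\ref{lem:affine}, translated and rescaled, gives an affine function $L$ such that
\begin{equation}\label{eq:S}
P_t[\beta_W(\cdot,t)](y)\le P_{2t}[(w-L)^2](y)\lesssim t\,S_f(y,t)^2.
\end{equation}
This proves the first statement.

Let $f_1$ be the restriction of $f$ to $B'\times\{\tau<|z_N|<1\}$, and $f_2=f-f_1$. Let $W_1$ be the Newtonian potential solving $\Delta W_1=-\divv f_1$, and $W_2=W-W_1$.

\emph{The term $W_1$.} Taking the unitary Fourier transform in $z'$, the trace $w_1$ of $W_1$ is given by
\[
\widehat w_1(\xi)=\frac12\int_\R e^{-|\xi||s|}\,\Big(\frac{i\xi}{|\xi|},\operatorname{sgn}s\Big)\cdot\widehat f_1(\xi,s)\,ds.
\]
In particular $w_1\in L^2$. By the Cauchy--Schwarz inequality,
\[
|\widehat w_1(\xi)|^2\le\frac12\int_\R|s|e^{-2|\xi||s|}ds\int_\R|\widehat f_1(\xi,s)|^2\frac{ds}{|s|}=\frac1{4|\xi|^2}\int_\R|\widehat f_1(\xi,s)|^2\frac{ds}{|s|}.
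\]
By Plancherel's theorem,
\[
\int_{\R^n}\beta_{W_1}(y,t)\,dy=\int|\widehat w_1|^2\big(1-(1+t|\xi|^2)e^{-t|\xi|^2}\big)\,d\xi.
\]
Since $\int_0^\infty(1-(1+s)e^{-s})s^{-2}ds=1$, it follows that
\[
\log\tau^{-2}\int_{\R^n}Q^\tau_{W_1}\le\int|\xi|^2|\widehat w_1|^2\,d\xi\le\frac14\int\frac{|f_1|^2}{|z_N|}\,dz\le\frac14|B'|\log\tau^{-2}.
\]
Thus $\fint_{B'}Q_{W_1}^\tau\le1/4$.

\emph{The term $W_2$.} Let $T>1$. Suppose that $y\in B'$ and
\[
T\tau\le\sqrt t\le\dist(y,\partial B')/T.
\]
In the balls $B((y,0),2^j\sqrt t)$ with $2^j\le T$, the field $f_2$ vanishes outside $\{|z_N|\le\tau\}$. Hence $S_{f_2}(y,t)\lesssim T^{-1/q}$. For fixed $T$ and $\eta$, the remaining pairs $(y,t)$ form a proportion $o(1)$ of $B'\times(\tau^2,1)$ with respect to $dy\,dt/t$, as $\tau\to0$. By \eqref{eq:S},
\[
\fint_{B'}Q^\tau_{W_2}\lesssim T^{-2/q}+o(1),
\]
uniformly in $f$ and $B'$. Choose $T$ large, then $\tau$ small, and use the triangle inequality for the seminorm $(\fint_{B'}Q_W^\tau)^{1/2}$.
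\end{proof}

\begin{lemma}\label{lem:average}
Let $\eta\in(0,1)$ and $\tau=\tau(n,\eta)$. If $k$ is small, depending on $n$ and $\eta$, then every blow-up in Lemma~\ref{lem:structure} satisfies $D_\chi^\tau(\cdot,1)\le C(n)\ve^2$ on $\overline{B_2}$. Moreover, for all $z\in B_1$ with $|z_N|\le1-\eta$, we have $\nu(B(z,1))>0$ and
\[
\frac1{\nu(B(z,1))}\int_{\overline{B(z,1)}}D^\tau_\chi(y,1)\,d\nu(y)\le\Big(\frac14+2\eta\Big)\ve^2.
\]
\end{lemma}

\begin{proof}
Consider any sequence of blow-ups with $\ve_j\to0$, and points $z_j\to z$ as in the statement. It suffices to verify the conclusions for large $j$ along a subsequence.

By Lemma~\ref{lem:structure}, we may assume that $W_j\to W$ locally uniformly and that $f_j\rightharpoonup f$ in $L^q_\loc$. Then $|f|\le1$, and $W$ satisfies the hypotheses of Lemma~\ref{lem:linear}. By the growth bound in \eqref{eq:W}, $Q^\tau_{W_j}\to Q_W^\tau$ locally uniformly. So Lemma~\ref{lem:expansion} gives
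\[
\ve_j^{-2}D^\tau_{\chi_j}(y,1)\le Q_W^\tau(y')+o(1)\qquad\text{uniformly on }\overline{B_2}.
\]

Also $\nu_j/c_j\rightharpoonup\Delta(z_N^+)=\HH^n|_{\R^n\times\{0\}}$ in $B_3$. The ball $B(z,1)$ meets this hyperplane in an $n$-dimensional ball with radius in $[\eta,1]$, and $\partial B(z,1)$ is null for the limit measure. Both conclusions now follow from Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Proof of the first part of Theorem~\ref{thm:upper}}
Fix $\eta$ and $\tau=\tau(n,\eta)$, and let $k$ be small. Write $D=D^\tau_{\one_{\Omega_1}}$. Suppose that $\ld(\omega_1,\cdot)>s$ on a subset of $E$ of positive measure.

If $d(x)=1$, then every blow-up at $x$ satisfies $1/4<P_1\chi(0)<3/4$, by \eqref{eq:chi} and Lemma~\ref{lem:structure}. Hence $1/4\le P_t\one_{\Omega_1}(x)\le3/4$ for all small $t$. By Lemma~\ref{lem:one}, we can choose $r_0>0$ and a set $E'\subset E$ of positive measure such that, for all $x\in E'$ and $r\le r_0$,
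\[
d(x)=1,\qquad\omega_1(B(x,r))\le r^s,\qquad1/4\le P_{r^2}\one_{\Omega_1}(x)\le3/4.
\]
Then $\mu=\omega_1|_{E'}/\omega_1(E')$ satisfies the hypotheses of Lemma~\ref{lem:entropy} with $\chi=\one_{\Omega_1}$.

For $x\in\operatorname{supp}\mu$ define
\[
\mathcal M(x,r)=\fint_{B(x,r)}\Big(\fint_{B(z,r)}D(y,r)\,d\mu(y)\Big)dz\in[0,1].
\]
By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\int\mathcal M(x,r)\,d\mu(x)=\int D(y,r)\,d\mu(y).
\end{equation}

Let $x\in E'$ be an $\omega_1$-density point of $E'$. Take a blow-up $(U,\nu,\chi)$ along radii $r_j$ that realize $\limsup_{r\to0}\mathcal M(x,r)$, and use the coordinates of Lemma~\ref{lem:structure}. The corresponding rescalings of $\omega_1|_{E'}$ also converge to $\nu$.

The weak-$*$ convergence of $\chi_j=\one_{\Omega_1}(x+r_j\,\cdot)$ implies that $\delta_{\chi_j}\to\delta_\chi$ pointwise. The functions $D(x+r_j\,\cdot,r_j)=D^\tau_{\chi_j}(\cdot,1)$ are equicontinuous, so they converge to $D_\chi^\tau(\cdot,1)$ uniformly on $\overline{B_2}$. By Lemma~\ref{lem:average},
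\[
\limsup_j\fint_{B(x+r_jz,r_j)}D(y,r_j)\,d\mu(y)\le
\begin{cases}(\frac14+2\eta)\ve^2,&z\in B_1,\ |z_N|\le1-\eta,\\ C\ve^2,&z\in B_1,\ |z_N|>1-\eta.\end{cases}
\]
Integrating in $z$ and using Fatou's lemma, we get $\limsup_{r\to0}\mathcal M(x,r)\le(\frac14+C\eta)\ve^2$.

This holds for $\mu$-a.e. $x$. By Fatou's lemma again, \eqref{eq:fubini} and Lemma~\ref{lem:entropy},
\[
s\le n+\Big(\frac14+C\eta\Big)\ve^2=n+(1+4C\eta)\frac{k^2}{(1-k)^2}.
\]
Since $C$ depends only on $n$ and $\eta$ was arbitrary, the first part of the theorem follows.\qed

\section{The planar upper bound and examples via quasiconformal mappings}

Here a quasiconformal mapping is called $k$-quasiconformal if its Beltrami coefficient is bounded by $k$.

\subsection{Proof of the second part of Theorem~\ref{thm:upper}}
We use the following variant of the factorization in \cite[Section 5]{GM}, which can be applied to two domains at once.

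\begin{lemma}\label{lem:factor}
Let $\Omega\subset\R^2$ be a bounded domain and $p\in\Omega$. There is a symmetric matrix $\widetilde A$ on $\Omega$ with $\det\widetilde A=1$, $k(\widetilde A)\le k(A)$ and $\omega^p_{\Omega,\widetilde A}=\omega^p_{\Omega,A}$.
\end{lemma}

\begin{proof}
Let $u$ be as in \eqref{eq:green}, and $J=M\nabla u$. Where $\nabla u\ne0$, let $\Gamma$ be the symmetric traceless matrix with $\Gamma(J+\nabla u)=J-\nabla u$. Elsewhere put $\Gamma=0$. Such a matrix is a multiple of a reflection, so $\|\Gamma\|\le k(A)$. The matrix $\widetilde A=(Id+\Gamma)(Id-\Gamma)^{-1}$ is symmetric, has determinant $1$, and satisfies $k(\widetilde A)\le k(A)$ and $\widetilde A\nabla u=J$.

Given $\psi\in C_c^\infty(\R^2)$, let $v$ solve $L_{\widetilde A}v=0$ with $\psi-v\in W_0^{1,2}(\Omega)$. This is the Perron solution \cite[Chapter 9]{HKM}. By \cite{Me}, $v\in W^{1,2+\delta}_\loc(\Omega)$ for some $\delta>0$, while $u\in W^{1,s}$ for all $s<2$. Splitting with a cutoff around $p$ and using density, we obtain
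\[
\int_\Omega J\cdot\nabla(\psi-v)=\psi(p)-v(p),\qquad\int_\Omega J\cdot\nabla v=\int_\Omega\widetilde A\nabla v\cdot\nabla u=0.
\]
Comparing with \eqref{eq:green} gives $v(p)=\int\psi\,d\omega^p_{\Omega,A}$.
\end{proof}

Apply the lemma in $\Omega_1$ and in $\Omega_2$, and set $\widetilde A=Id$ elsewhere. The Beltrami coefficient associated with $\widetilde A$ has modulus $\|\Gamma\|\le k$. Let $\phi$ be a quasiconformal homeomorphism of $\C$ with this coefficient. Then $\phi$ carries $\omega_i$ to the harmonic measure of $\phi(\Omega_i)$; see \cite[Sections 4 and 5]{GM} and \cite[14.51]{HKM}.

These two harmonic measures are mutually absolutely continuous on $\phi(E)$. By Bishop's theorem \cite{Bi} (see also \cite{AMTV}), their restrictions to $\phi(E)$ are absolutely continuous with respect to length on a rectifiable set. So for every $\delta>0$ they are carried by countably many rotated $\delta$-Lipschitz graphs.

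The image of such a graph under $\phi^{-1}$ is the image of a line under a $(k+O(\delta))$-quasiconformal mapping of $\C$. By Smirnov's theorem \cite{Sm}, its dimension is at most $1+(k+O(\delta))^2$. Letting $\delta\to0$, we see that $\omega_1|_E$ is carried by a set of dimension at most $1+k^2$. This implies the stated bound for $\ld(\omega_1,\cdot)$.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
We use a holomorphic motion of self-similar arcs, an idea that goes back to Astala, Rohde and Schramm. For small $\sigma\in\C$ let $b=(1+\sigma)/3$ and
\[
S_0(z)=bz,\qquad S_1(z)=b+(1-2b)z,\qquad S_2(z)=1-b+bz.
\]
There is a unique continuous $\gamma_\sigma:[0,1]\to\C$ with $\gamma_\sigma((i+s)/3)=S_i(\gamma_\sigma(s))$ for $i=0,1,2$. It is holomorphic in $\sigma$, and $\gamma_0(s)=s$. Fix $\sigma_0>0$ such that $\sup_s|\gamma_\sigma(s)-s|<1/20$ for $|\sigma|<\sigma_0$.

We claim that $\gamma=\gamma_\sigma$ is injective for $|\sigma|<\sigma_0$. If not, choose $s<t$ with $\gamma(s)=\gamma(t)$ and $t-s$ maximal. Then $t-s<1/10$. If $s$ and $t$ lie in the same closed third of $[0,1]$, self-similarity produces such a pair with a gap three times as large. Otherwise they lie on opposite sides of a point $e\in\{1/3,2/3\}$. Since $S_0$ and $S_2$ have the same multiplier,
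\[
\gamma(e+x/3)-\gamma(e)=b\,\big(\gamma(e+x)-\gamma(e)\big)\qquad\text{for }|x|\le1/3.
\]
This again triples the gap, which proves the claim.

By S{\l}odkowski's theorem \cite[Chapter 12]{AIM}, $\gamma_\sigma$ extends to a $k$-quasiconformal homeomorphism $\phi$ of $\C$, with $k=|\sigma|/\sigma_0$. Let $\Omega_1,\Omega_2$ be the images under $\phi$ of the two half-discs with diameter $[0,1]$. Let $E=\gamma_\sigma((0,1))$ and
\[
A=\Big(\frac{D\phi\,D\phi^T}{\det D\phi}\Big)\circ\phi^{-1}.
\]
Then $A$ is symmetric and $k(A)\le k$. By \cite[14.51]{HKM}, both $\omega_i|_E$ are equivalent to the image of Lebesgue measure under $\gamma_\sigma$.

For almost every $s$, the three ternary digits of $s$ occur with equal frequencies. The image of the $j$-th triadic interval containing $s$ then has diameter $|b^2(1-2b)|^{j/3}e^{o(j)}$. Since $\phi$ is quasisymmetric and $27b^2(1-2b)=1-3\sigma^2-2\sigma^3$, almost everywhere on $E$ the local dimension exists and equals
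\[
\frac{3\log3}{3\log3-\log|1-3\sigma^2-2\sigma^3|}=1-\frac{\operatorname{Re}\sigma^2}{\log3}+O(|\sigma|^3).
\]
Taking $\sigma=k\sigma_0$ and $\sigma=ik\sigma_0$ proves the proposition for $n=1$.

For $n\ge2$, use the NTA domains $\Omega_i\times(0,1)^{n-1}$, the set $E\times(0,1)^{n-1}$ and the matrix $A\oplus Id$. Near this set, the planar Green function of $\Omega_i$ is a positive solution that vanishes on the boundary. By the boundary Harnack principle and the standard comparison between Green function and elliptic measure \cite{CFMS,Ke}, the new elliptic measures are locally comparable to $\omega_i\times\mathcal L^{n-1}$. This adds $n-1$ to the local dimension.\qed

\end{document}
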